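\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Global existence and polynomial bounds for the critical nonlinear wave equation with Lipschitz time dependent coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global well-posedness in the energy space for the critical wave equation
\[
\partial_\alpha\big(g^{\alpha\beta}(t,x)\partial_\beta\phi\big)=\phi^5,\qquad (t,x)\in\R\times\R^3,
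\]
assuming only that the first derivatives of the Lorentzian coefficients lie in $L^1_{loc}(\R;L^\infty)$. This covers Lipschitz coefficients, and existence fails for every weaker modulus of continuity. For smooth coefficients, global existence is due to Zhou and Lai. We also bound the critical Strichartz norm by a \emph{polynomial} in the energy. This is new even for constant coefficients, where Tao proved an exponential bound and tentatively conjectured a polynomial one. The polynomial bound holds globally in time for small asymptotically flat perturbations of Minkowski space. The proofs rest on a Strichartz inequality without loss of derivatives for Lipschitz coefficients, and on a subdivision of spacetime into Lorentz frames in which the energy drops by a fixed factor at each step.

\medskip\noindent{\bf Keywords:} Lipschitz coefficients, critical nonlinearity, Strichartz inequality, Lorentz frames, polynomial bounds.
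\end{abstract}

\section{Introduction}

We study real solutions of the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
&P\phi:=\partial_\alpha\big(g^{\alpha\beta}(t,x)\partial_\beta\phi\big)=\phi^5\quad\text{in }\R\times\R^3,\\
&(\phi,\phi_t)|_{t=t_0}=(f_1,f_2)\in\HH:=\dot H^1(\R^3)\times L^2(\R^3).
\end{aligned}\right.
\end{equation}
Greek indices run from $0$ to $3$, Latin indices from $1$ to $3$, and $\partial=(\partial_t,\nabla)$. The matrix $g=(g^{\alpha\beta})$ is real and symmetric, and for some $A\ge1$
\begin{equation}\label{hyp}
|g^{\alpha\beta}|\le A,\qquad g^{00}\le -A^{-1},\qquad g^{ij}\xi_i\xi_j\ge A^{-1}|\xi|^2 .
\end{equation}
The case $g^{00}=-1$, $g^{0j}=0$ is the equation $\phi_{tt}-\partial_i(g^{ij}\partial_j\phi)+\phi^5=0$. We write $m=\mathrm{diag}(-1,1,1,1)$ and, for a time interval $I$,
\begin{gather*}
\mu(t)=\|\partial g(t,\cdot)\|_{L^\infty},\qquad M(I)=\int_I\mu\,dt,\\
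e=\tfrac12|\partial\phi|^2+\tfrac16\phi^6,\qquad E(t)=\int_{\R^3}e\,dx,\qquad E_I=\sup_{t\in I}E(t).
\end{gather*}
Both $M$ and $E$ are invariant under the scaling of the equation.

We begin with earlier work. For $g=m$, global smooth solutions were obtained by Rauch \cite{Ra} for small energy, by Struwe \cite{St} for radial data and by Grillakis \cite{Gr} in general. Shatah and Struwe \cite{SS} treated the energy space. Decay, scattering and spacetime bounds depending only on the energy are due to Bahouri and Shatah \cite{BS}, Bahouri and G\'erard \cite{BG} and Nakanishi \cite{Na}. Tao \cite{Tao} proved the explicit estimate
\[
\|\phi\|_{L^4_tL^{12}_x(\R\times\R^3)}\le C(1+E)^{CE^{105/2}}.
\]
He tentatively conjectured that a polynomial bound holds, as it does for radial solutions.

For smooth variable coefficients, global existence was proved by Ibrahim and Majdoub \cite{IM} when $g$ is independent of time. Zhou and Lai \cite{ZL} allowed time dependence, using an optical function, a null frame and curvature comparison. Burq, Lebeau and Planchon \cite{BLP} treated smooth bounded domains, which give rise by reflection to Lipschitz metrics of a special form. General Lipschitz coefficients present a difficulty already in the local theory. The full range of Strichartz inequalities holds for coefficients with two derivatives (Smith \cite{Sm}, Tataru \cite{Ta}), and below this regularity there is a loss of derivatives for sharp admissible exponents \cite{SSo,STa}. Frey and Mesfun \cite{FM} recently obtained Strichartz inequalities for Lipschitz coefficients with a product structure.

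Our main result needs neither second derivatives nor any structure. We say that $\phi$ \emph{scatters} if there are finite energy solutions of $P\phi_\pm=0$ with $\|\partial(\phi-\phi_\pm)(t)\|_{L^2}\to0$ as $t\to\pm\infty$.

\begin{theorem}\label{main}
Assume \eqref{hyp} and $\mu\in L^1_{loc}(\R)$. For all $(f_1,f_2)\in\HH$, problem \eqref{eq} has a unique solution with $(\phi,\phi_t)\in C(\R;\HH)$ and $\phi\in L^5_{loc}(\R;L^{10})$. If $M(I)<\infty$ and $t_1\in I$, then $E_I\le Ce^{CM(I)}E(t_1)$ and
\begin{equation}\label{poly}
\|\phi\|_{L^5(I;L^{10})}^5\le C\,(1+M(I))\,(1+E_I)^N ,
\end{equation}
where $N$ is an absolute constant and $C$ depends only on $A$. On such an interval the solution is a locally Lipschitz function of the data. If $M(\R)<\infty$, then $\phi$ scatters. If $g$ is smooth and $f_1,f_2\in C_0^\infty$, then $\phi$ is smooth.
\end{theorem}

For $g=m$ we have $M(\R)=0$. Thus \eqref{poly}, together with the Strichartz inequality, proves the polynomial bound conjectured in \cite{Tao}. The theorem of \cite{ZL} is also recovered, and is not used in the proof. The Lipschitz condition cannot be replaced by any weaker modulus of continuity.

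\begin{theorem}\label{sharp}
Let $\omega$ be a concave modulus of continuity with $\omega(h)/h\to\infty$ as $h\to0$. There are a function $a:\R\to[\frac12,\frac32]$ with $|a(t)-a(s)|\le\omega(|t-s|)$, and data at $t=0$ of arbitrarily small energy, for which $\phi_{tt}-a(t)\Delta\phi+\phi^5=0$ has no distributional solution with $(\phi,\phi_t)\in L^\infty([0,T];\HH)$ for any $T>0$.
\end{theorem}

Theorem \ref{main} follows from two lemmas. The first is a quantitative form of the non-concentration of energy. For a smooth function $\phi$ with compact spatial support and $K>0$, put
\[
r_K(t)=\inf\Big\{r>0:\ \sup_x\int_{|y-x|\le r}\phi^2(t,y)\,dy\ge \frac{r^2}{K}\Big\}\in(0,\infty].
\]
This function is lower semicontinuous, and the infimum is attained when it is finite. We call $g$ \emph{regular} if it is smooth with all derivatives bounded.

\begin{lemma}[Non-concentration lemma]\label{NC}
There are an absolute constant $N_1$ and $C_0=C_0(A)$ with the following property. Let $g$ be regular and satisfy \eqref{hyp}, and let $I$ be a compact interval. Let $\phi$ be smooth, with compact spatial support, and solve $P\phi=\phi^5+F$ for $t$ in a neighborhood of $I$. Let $K\ge C_0(1+E_I)$ and $\delta=K^{-N_1}$. Suppose that
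\begin{equation}\label{small}
\begin{gathered}
|g(t,x)-g(s,y)|\le\delta\Big(1+\frac{|x-y|}{|I|}\Big)\qquad(t,s\in I,\ x,y\in\R^3),\\
\int_I\int\big(|\partial g||\partial\phi|^2+|F||\partial\phi|\big)\,dx\,dt\le\delta,\qquad \sup_{t\in I}\int|F|^{6/5}dx\le\delta .
\end{gathered}
\end{equation}
Then $\displaystyle\int_I\frac{dt}{r_K(t)}\le K^{N_1}$.
\end{lemma}

The proof uses the classical dilation identity \cite{Gr,SS,BS} and an induction on energy, in the tradition of \cite{Bo,Na,Tao}. In those inductions each step removes a small amount of energy, and the number of steps is at least a power of $E$. Here each step removes a fixed \emph{fraction}. If a small ball carries most of the energy, then far from that ball the energy-momentum vector is nearly null, and a local Lorentz transformation makes the energy small. So $O(\log E)$ steps suffice. Lorentz transformations were used to lower the energy of a minimal blow-up solution by Kenig and Merle \cite{KM}.

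\begin{lemma}[Strichartz inequality]\label{STR}
Assume \eqref{hyp} and $M(I)\le1$, and let $t_0\in I$. If $\frac1p+\frac3q=\frac12$ and $6\le q<14$, then every $\phi$ with $(\phi,\phi_t)\in L^\infty(I;\HH)$ and $P\phi\in L^1(I;L^2)$ satisfies
\begin{equation}\label{str}
\|\phi\|_{L^p(I;L^q)}+\|\partial\phi\|_{L^\infty(I;L^2)}\le C\big(\|\partial\phi(t_0)\|_{L^2}+\|P\phi\|_{L^1(I;L^2)}\big),
\end{equation}
with $C=C(A,q)$.
\end{lemma}

This range contains $(p,q)=(5,10)$ and $(4,12)$, and \eqref{str} is false for $q>14$ (Remark \ref{q14}). Up to the endpoint, it is the range obtained by Blair, Smith and Sogge \cite{BSS} on smooth manifolds with boundary. We truncate the coefficients in frequency as in \cite{Sm,Ta}. The idea of combining short time dispersion with a count of how often a wave can refocus comes from the work of Koch, Smith and Tataru \cite{KST1,KST2} on spectral clusters for Lipschitz metrics.

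As an application we treat asymptotically flat coefficients, for which $M(\R)$ may be infinite.

\begin{theorem}\label{AF}
For $0<\gamma\le1$ there are $\varepsilon,C,N>0$ such that, if
\begin{equation}\label{af}
|\partial^\alpha(g-m)|\le\varepsilon\jb{x}^{-\gamma-|\alpha|}\qquad(|\alpha|\le2),
\end{equation}
then every solution given by Theorem \ref{main} scatters and satisfies
\[
\|\phi\|_{L^5(\R;L^{10})}\le C(1+E(t_0))^N .
\]
\end{theorem}

Looi and Tohaneanu \cite{LT} proved scattering, without a bound, under \eqref{af} and two further decay conditions near the light cone. Dodson and Looi \cite{DL} obtained an exponential bound for short range perturbations, assuming a priori bounds on the solution in $\dot H^5\times\dot H^4$ and $L^2\times\dot H^{-1}$.

Our exponents $N$ are effective but large, and we do not determine the best ones. We also leave open the endpoint $q=14$, and whether the second derivatives in \eqref{af} are needed.

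Section 2 proves Lemma \ref{STR}. Section 3 constructs the Lorentz frames, and Section 4 uses them to prove Lemma \ref{NC}. Theorems \ref{main} and \ref{AF} are proved in Section 5, and Theorem \ref{sharp} in Section 6. Constants $C$ may vary from line to line and depend only on $A$, $q$ and $\gamma$, unless we say otherwise.

\section{Strichartz inequality}

Put $b^j=-g^{0j}/g^{00}$, $h^{ij}=-g^{ij}/g^{00}$ and
\[
Q=\partial_t^2-\partial_j\big(2b^j\partial_t+h^{ij}\partial_i\big).
\]
Then $|Q\phi-P\phi/g^{00}|\le C\mu|\partial\phi|$. Multiplication by $\phi_t$ and Gronwall's inequality give
\begin{equation}\label{en}
\|\partial\phi\|_{L^\infty(I;L^2)}\le Ce^{CM(I)}\big(\|\partial\phi(t_0)\|_{L^2}+\|Q\phi\|_{L^1(I;L^2)}\big),
\end{equation}
and likewise with $P$ in place of $Q$. By Friedrichs' commutator lemma, \eqref{en} extends to all $\phi$ as in Lemma \ref{STR}, and $(\phi,\phi_t)\in C(I;\HH)$. In particular, such solutions of the linear problem are unique.

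To construct them, extend $g$ from a compact interval $I$ so that it is independent of $t$ on either side of $I$, mollify, and take weak limits. This procedure preserves \eqref{hyp} and does not increase $M(I)$. It therefore suffices to prove Lemma \ref{STR} for regular $g$, compact $I$ and smooth $\phi$.

We first work at frequency one. Let $D=-i\nabla$. Fix real smooth cutoffs $\chi,\tilde\chi$ such that $\chi=1$ on $\{\frac12\le|\xi|\le2\}$ and $\tilde\chi=1$ on $\{\frac14\le|\xi|\le4\}$, supported in $\{\frac13\le|\xi|\le3\}$ and $\{\frac15\le|\xi|\le5\}$ respectively.

For a symbol $a(x,\xi)$ supported in $|\xi|\le5$, put $[a]=\sup_{|\beta|\le5}\|\partial_\xi^\beta a\|_{L^\infty}$. The operator $a(x,D)$ has kernel $k(x,x-y)$ and the Weyl operator $a^w$ has kernel $k(\frac{x+y}2,x-y)$, where $|k(x,z)|\le C[a]\jb z^{-5}$. By the mean value theorem in the first variable of $k$, the following bounds hold in operator norm on every $L^r$:
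\begin{equation}\label{calc}
\begin{gathered}
\|a(x,D)\|+\|a^w\|\le C[a],\qquad \|a^w-a(x,D)\|\le C[\nabla_xa],\\
\|a(x,D)a'(x,D)-(aa')(x,D)\|\le C[a][\nabla_xa'].
\end{gathered}
\end{equation}

Let $0<\theta\le1$, and let $J\subset I$ be an interval with $M(J)\le\theta$. Let $b_\theta,h_\theta$ be the convolutions of $b,h$ in $x$ with a nonnegative mollifier of width $1/\theta$. Then $|b-b_\theta|+|h-h_\theta|\le C\mu/\theta$. Put
\[
d=\big((b_\theta\cdot\xi)^2+h_\theta^{ij}\xi_i\xi_j\big)^{1/2},\qquad a_\pm=\tilde\chi(\xi)(-b_\theta\cdot\xi\pm d).
\]
Each of the symbols $a=a_\pm$ satisfies
\begin{equation}\label{sym}
|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\theta^{|\alpha|},\qquad
|\partial_{t,x}\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\,\mu(t)\,\theta^{|\alpha|}.
\end{equation}
The operator $a^w$ is bounded and self-adjoint on $L^2$. Let $U(t,s)$ be the unitary propagator of $\mathcal L=\partial_t+ia^w$. It preserves the Schwartz class, since $a^w$ is bounded on all polynomially weighted Sobolev spaces.

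\begin{lemma}\label{disp}
For $t,s\in J$ we have $\|U(t,s)\chi(D)\|_{L^1\to L^\infty}\le C(\theta^2+\jb{t-s}^{-1})$.
\end{lemma}

\begin{proof}
By translation and time reversal, it suffices to bound the function $U(T,0)\chi(D)\delta_0$ for $[0,T]\subset J$, where $\delta_0$ is the Dirac mass. For $T\le1$, use the boundedness of $a^w$ on $L^\infty$. Let $T\ge1$. The bounds \eqref{sym} and $M(J)\le\theta$ remain true if $\theta$ is increased while $a$ is kept fixed. So we may replace $\theta$ by $\max(\theta,T^{-1/2})$. We then have $\theta^2T\ge1$, and must prove the bound $C\theta^2$.

There is $t'\in[0,T]$ with $\mu(t')\le\theta/T$. Joining $(0,0)$ to $(t,x)$ through $(t',0)$ and $(t',x)$, we obtain
\begin{equation}\label{osc}
|\partial_\xi^\beta(a(t,x,\xi)-a(0,0,\xi))|\le C_\beta\,\theta\,(1+|x|/T),\qquad 0\le t\le T.
\end{equation}
Write $\chi=\sum\chi_{\xi_0}$, where $\xi_0$ runs through a maximal $\theta$-separated subset of $\operatorname{supp}\chi$, the function $\chi_{\xi_0}$ is supported in $|\xi-\xi_0|\le2\theta$, and $|\partial^\beta\chi_{\xi_0}|\le C_\beta\theta^{-|\beta|}$. Fix $\xi_0$ and set
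\[
v=U(t,0)\chi_{\xi_0}(D)\delta_0,\qquad V=\nabla_\xi a(0,0,\xi_0),\qquad X=\frac{x-tV}{\theta T},\qquad Y=\frac{D-\xi_0}{\theta}.
\]
The commutators $[X_j,Y_k]$ are scalars of modulus at most $1$. Put
\[
\mathcal N(t)=\sum_{|\alpha|+|\beta|\le6}\|X^\alpha Y^\beta v(t)\|_{L^2}.
\]
Then $\mathcal N(0)\le C\theta^{3/2}$.

Since $\mathcal Lv=0$, the function $\mathcal LX^\alpha Y^\beta v$ is a linear combination of the terms
\[
(\mathrm{ad}_X^{\alpha'}\mathrm{ad}_Y^{\beta'}\mathcal L)X^{\alpha-\alpha'}Y^{\beta-\beta'}v,\qquad(\alpha',\beta')\ne0.
\]
If $\beta'\ne0$, the commutator has norm at most $C\mu/\theta$ on $L^2$, by \eqref{sym} and $\theta T\ge1$. If $\beta'=0$ and $|\alpha'|\ge2$, its norm is at most $C(\theta T)^{-2}\le C/T$. There remains
\[
[\mathcal L,X_j]=(\theta T)^{-1}\big((\partial_{\xi_j}a)^w-V_j\big).
\]
By \eqref{calc}, the operator $(\partial_{\xi_j}a)^w-(\partial_{\xi_j}a)(t,x,D)$ has norm at most $C\theta$. By \eqref{osc}, the kernel of $(\partial_{\xi_j}a)(t,x,D)-(\partial_{\xi_j}a)(0,0,D)$ is bounded by $C\theta(1+|y|/T)\jb{x-y}^{-4}$. Moreover $|x|/T\le C+|X|$, and $|\partial_{\xi_j}a(0,0,\xi)-V_j|\le C|\xi-\xi_0|$. Hence
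\[
\|[\mathcal L,X_j]f\|_{L^2}\le CT^{-1}\big(\|f\|_{L^2}+\|Xf\|_{L^2}+\|Yf\|_{L^2}\big).
\]
Altogether $\mathcal N'\le C(\mu/\theta+1/T)\mathcal N$, so $\mathcal N(T)\le C\theta^{3/2}$. The Sobolev inequality $\|f\|_{L^\infty}\le C\theta^{3/2}\sum_{|\beta|\le2}\|Y^\beta f\|_{L^2}$ now gives
\[
|v(T,x)|\le C\theta^3\big\langle(x/T-V)/\theta\big\rangle^{-4}.
\]

The vector $V$ depends only on $\xi_0/|\xi_0|$, through a bi-Lipschitz map of the unit sphere onto an ellipsoid. So any ball of radius $\theta$ contains $V$ for at most $C/\theta$ of the points $\xi_0$. Summing over $\xi_0$ gives $C\theta^2$.
\end{proof}

\begin{lemma}\label{one}
Let $M(I)\le1$, $2<q<\infty$, $\sigma=1-2/q$ and $p>3/\sigma$. Suppose that $w$ has spatial Fourier support in $\{\frac12\le|\xi|\le2\}$ and that $\|\partial w\|_{L^\infty(I;L^2)}+\|Qw\|_{L^1(I;L^2)}\le1$. Then $\|w\|_{L^p(I;L^q)}\le C_{p,q}$.
\end{lemma}

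\begin{proof}
Let $\theta$ and $J$ be as above, and let $\Omega\subset J$ be measurable. Interpolating Lemma \ref{disp} with unitarity gives
\[
\|\chi(D)U(t,t')\chi(D)\|_{L^{q'}\to L^q}\le C(\theta^{2\sigma}+|t-t'|^{-\sigma}).
\]
Since $\iint_{\Omega\times\Omega}|t-t'|^{-\sigma}dt\,dt'\le C|\Omega|^{2-\sigma}$, the $TT^*$ argument yields, for $s\in J$,
\begin{equation}\label{TT}
\int_\Omega\|\chi(D)U(t,s)f\|_{L^q}dt\le C\big(\theta^\sigma|\Omega|+|\Omega|^{1-\sigma/2}\big)\|f\|_{L^2}.
\end{equation}

Put $v_\pm=(\partial_t+ia_\mp^w)w$. Where $\tilde\chi=1$ we have $a_++a_-=-2b_\theta\cdot\xi$ and $a_+a_-=-h_\theta^{ij}\xi_i\xi_j$. Therefore \eqref{calc} and \eqref{sym} give
\[
\|v_\pm\|_{L^2}\le C,\qquad \|(\partial_t+ia_\pm^w)v_\pm-Qw\|_{L^2}\le C\mu/\theta .
\]
The last error has integral at most $C$ over $J$. By Duhamel's formula, the bound \eqref{TT} holds for $\chi(D)v_\pm$, with $\|f\|_{L^2}$ replaced by a constant.

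Next, $v_--v_+=2i(\tilde\chi d)^ww$. Apply $(\chi/d)(x,D)\chi(D)$ to this identity, and use \eqref{calc} and Bernstein's inequality $\|w\|_{L^q}\le C$. We get $\|w\|_{L^q}\le C\sum_\pm\|\chi(D)v_\pm\|_{L^q}+C\theta$. Consequently
\begin{equation}\label{lev}
\int_\Omega\|w(t)\|_{L^q}dt\le C'\big(\theta^\sigma|\Omega|+|\Omega|^{1-\sigma/2}\big),
\end{equation}
where $C'$ is independent of $\theta$, and we may assume $\|w(t)\|_{L^q}\le C'$.

Given $0<y\le C'$, choose $\theta$ by $C'\theta^\sigma=y/2$. Divide $I$ into at most $2/\theta$ intervals $J$ with $M(J)\le\theta$. By \eqref{lev}, the set $\Omega=\{t\in J:\|w(t)\|_{L^q}>y\}$ has measure at most $Cy^{-2/\sigma}$. Summing over $J$,
\[
|\{t\in I:\|w(t)\|_{L^q}>y\}|\le Cy^{-3/\sigma}.
\]
Since $p>3/\sigma$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{STR}]
The case $q=6$ is \eqref{en} and Sobolev's inequality. On the line $\frac1p+\frac3q=\frac12$, the condition $p>3/\sigma$ is equivalent to $q<14$. Let $\Delta_\lambda$, $\lambda\in2^{\mathbb Z}$, be the Littlewood--Paley projections in $x$. Lemma \ref{one}, scaling and \eqref{en} give
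\[
\|\Delta_\lambda\phi\|_{L^pL^q}\le C\big(\|\partial\Delta_\lambda\phi(t_0)\|_{L^2}+\|Q\Delta_\lambda\phi\|_{L^1L^2}\big).
\]
We use the commutator theorem of Coifman and Meyer \cite{CM}: if $B$ has a symbol in $S^1_{1,0}$, then $\|[B,b]f\|_{L^2}\le C\|\nabla b\|_{L^\infty}\|f\|_{L^2}$, where $C$ depends on finitely many seminorms of the symbol. Apply this to finite sums $B=\sum\pm\partial_j\Delta_\lambda$, rescaled so that all $\lambda\ge1$, and average over the signs. Since $\partial_j[\Delta_\lambda,b]=[\partial_j\Delta_\lambda,b]-(\partial_jb)\Delta_\lambda$, we obtain
\[
\sum_\lambda\|[\Delta_\lambda,Q]\phi(t)\|_{L^2}^2\le C\mu(t)^2\|\partial\phi(t)\|_{L^2}^2 .
\]
As $p,q\ge2$, the Littlewood--Paley and Minkowski inequalities, together with \eqref{en}, give \eqref{str}.
\end{proof}

\begin{remark}\label{q14}
An example of the type found in \cite{SSo,STa} shows that \eqref{str} fails for $q>14$. Write $x=(x_1,y)$, and let $\theta=\lambda^{-1/3+\epsilon}$ with $\lambda$ large and $\epsilon>0$ small. For a nonnegative bump function $\varphi$ supported in $(1,2)$, take
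\begin{gather*}
P=-\partial_t^2+\big(1+\min(\theta^{-2}|y|^2,\theta^2)\big)\partial_1^2+\Delta_y,\\
\phi=\int\varphi(\xi/\lambda)\exp\Big(ix_1\xi-it\sqrt{\xi^2+2\xi/\theta}-\frac{\xi|y|^2}{2\theta}\Big)d\xi .
\end{gather*}
Then $\mu\le2$, and $P\phi$ is rapidly decreasing in $\lambda$. The square root equals $\xi+1/\theta+o(1)$. So for $|t|\le1$ the wave stays concentrated in a set of volume $\theta\lambda^{-2}$. The ratio of the two sides of \eqref{str} on $I=[0,\frac12]$ is at least $c\lambda^{-1+(7/3-\epsilon)(1/2-1/q)}$. This is unbounded if $q>14$ and $\epsilon$ is small.
\end{remark}

\section{Lorentz frames}

All constants in this section are absolute. We write $z=(t,x)$, denote by $B(z,R)$ the closed Euclidean ball in $\R^4$, and put $B_R=B(0,R)$.

\begin{definition}
A smooth function $\phi$ on $B_{100}$ is an \emph{$(H,\delta)$-wave} if $P\phi=\phi^5+F$ there, for some smooth symmetric $g$ and smooth $F$ such that
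\begin{itemize}
\item[(i)] $|g-m|\le\delta$;
\item[(ii)] $\int_{B_{100}}(|\partial g||\partial\phi|^2+|F||\partial\phi|)\,dz\le\delta H$;
\item[(iii)] $\int_{B_{100}\cap B(z,R)}|F|^{6/5}\le\delta HR$ for all $z$ and $R$;
\item[(iv)] $\int_{|x|\le100}e(0,x)\,dx\le H$.
\end{itemize}
\end{definition}

We always assume that $\delta$ is smaller than a suitable absolute constant.

A \emph{frame} is a map $\Phi(z)=z_1+\rho\Lambda z$, where $\rho>0$ and $\Lambda$ is a Lorentz matrix. Note that $\|\Lambda^{-1}\|=\|\Lambda\|$. The function $\phi_\Phi=\rho^{1/2}\phi\circ\Phi$ solves an equation of the same form, with coefficients $\Lambda^{-1}(g\circ\Phi)\Lambda^{-T}$ and source $\rho^{5/2}F\circ\Phi$. A change of variables gives the following rule. Suppose that $\Phi(B_{100})\subset B_{100}$ and that $\phi_\Phi$ satisfies (iv) with $\vartheta H$ in place of $H$, where $\vartheta\le1$. Then
\begin{equation}\label{change}
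\phi_\Phi\ \text{ is a }\ (\vartheta H,\ C\|\Lambda\|^5\vartheta^{-1}\delta)\text{-wave}.
\end{equation}

Let $\pp=-\phi_t\nabla\phi$, so that $|\pp|\le\frac12|\partial\phi|^2$. The energy-momentum tensor
\[
\Theta^\alpha_\beta=g^{\alpha\kappa}\partial_\kappa\phi\,\partial_\beta\phi-\delta^\alpha_\beta\big(\tfrac12g^{\kappa\lambda}\partial_\kappa\phi\,\partial_\lambda\phi+\tfrac16\phi^6\big)
\]
satisfies
\begin{equation}\label{div}
\partial_\alpha\Theta^\alpha_\beta=\nu_\beta:=F\partial_\beta\phi-\tfrac12(\partial_\beta g^{\kappa\lambda})\partial_\kappa\phi\,\partial_\lambda\phi .
\end{equation}
For an $(H,\delta)$-wave, $\int|\nu|\le C\delta H$ and $(-\Theta^\alpha_0)_\alpha=(e,\pp)+O(\delta|\partial\phi|^2)$.

\begin{lemma}\label{flux}
Let $\phi$ be an $(H,\delta)$-wave.
\begin{itemize}
\item[(a)] If $|t|\le25$, then $\int_{|x|\le50}e(t,x)\,dx\le(1+C\delta)H$.
\item[(b)] If $\ell$ is affine and $|\nabla\ell|\le1-\sqrt\delta$, then $\int_{\{x:(\ell(x),x)\in B_2\}}\phi^6(\ell(x),x)\,dx\le7H$.
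\end{itemize}
\end{lemma}

\begin{proof}
In (a) take $\ell\equiv t$. Let $\tilde\ell$ be $\ell$ truncated to the range $|\tilde\ell|\le(100-|x|)/2$. Integrating \eqref{div} with $\beta=0$ between $\{t=0\}$ and the graph of $\tilde\ell$ gives
\[
\int_{|x|\le100}\big(e-\nabla\tilde\ell\cdot\pp-C\delta|\partial\phi|^2\big)(\tilde\ell(x),x)\,dx\le(1+C\delta)H .
\]
The integrand is everywhere at least $\phi^6/6$. In case (a) it is at least $(1-C\delta)e$ for $|x|\le50$. Both claims follow.
\end{proof}

For $z_0=(t_0,x_0)\in B_2$ and $0<R\le8$, define
\[
\Psi(z_0,R)=\int_{|x-x_0|\le6R}\frac{|x-x_0|}{R}\,e(t_0,x)\,dx .
\]
Summing a geometric series and using Lemma \ref{flux}(a), we have
\begin{equation}\label{sum}
\sum_{R\in2^{\mathbb Z},\,R\le8}\Psi(z_0,R)\le CH .
\end{equation}
Let $v(z)=tx/\max(t^2,|x|^2)$. This field is homogeneous of degree zero and locally Lipschitz away from the origin, and $|v|\le1$. The next lemma says that when $\Psi(z_0,R)$ is small, the energy at distance about $R$ from $z_0$ moves with velocity close to $v$.

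\begin{lemma}\label{dil}
Let $\phi$ be an $(H,\delta)$-wave, $z_0\in B_2$, $0<R\le8$ and $\psi=\Psi(z_0,R)+\sqrt\delta H$. Then
\begin{gather}
\int_{B(z_0,R)}|z-z_0|\,\big(e-v(z-z_0)\cdot\pp\big)\,dz\le CR^2\psi,\label{d1}\\
\sup_{|t-t_0|\le R}\int_{|x-x_0|\le R}\phi^2(t,x)\,dx\le CR^2(\psi+\psi^{1/3}).\label{d2}
\end{gather}
\end{lemma}

\begin{proof}
By translation, scaling and time reversal, we may take $z_0=0$, $R=1$ and $0\le t\le1$. On the cylinder $0\le t\le1$, $|x|\le6$, each time slice has energy at most $2H$. Also $\int|\nu|+\int|F|^{6/5}\le C\delta H$ there, and $\psi\le CH$.

The weight $W=(\min(|x|,6-|x|)-t)_+$ satisfies $\partial_tW+|\nabla W|\le0$ and $W(0,x)\le|x|$. Multiplying \eqref{div} with $\beta=0$ by $W$ and integrating, we get
\begin{equation}\label{ext}
\int_{|x|\le3}(|x|-t)_+\,e(t,x)\,dx\le C\psi .
\end{equation}
In particular the shell $S=\{2\le|x|\le3\}$ has energy at most $C\psi$ at each time. Let $\kappa$ be the mean of $\phi(0,\cdot)$ over $S$, and put $w=\phi-\kappa$. Then $\kappa^6\le C\psi$. Poincar\'e's inequality at $t=0$ and integration in time give $\int_Sw^2(t,x)\,dx\le C\psi$.

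Let $\zeta(x)\ge0$ be a smooth cutoff, equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. Hardy's inequality $\int f^2/|x|\le\int|x||\nabla f|^2$, applied to $f=\zeta w(0,\cdot)$, yields
\begin{equation}\label{har}
\int_{|x|\le3}\frac{w^2(0,x)}{|x|}\,dx\le C\psi .
\end{equation}
We also have the crude bounds $\int_{|x|\le3}(w^2+w^6)(t,x)\,dx\le CH$. By H\"older's inequality, $\int_0^1\int_{|x|\le3}|wF|\le C\delta^{5/6}H\le C\psi$.

Consider the dilation current $J^\alpha=-\Theta^\alpha_\beta z^\beta-w\,g^{\alpha\beta}\partial_\beta\phi$. Since $\Theta^\alpha_\alpha=-g^{\kappa\lambda}\partial_\kappa\phi\,\partial_\lambda\phi-\frac23\phi^6$, we have
\[
\partial_\alpha J^\alpha=-\tfrac13\phi^6+\kappa\phi^5-\nu_\beta z^\beta-wF\le C\kappa^6+C|\nu|+|wF| .
\]
Furthermore $|J|\le C(e+w^2)$ and $J^0=te-x\cdot\pp+w\phi_t+O(\delta(e+w^2))$. By \eqref{har} and the Cauchy--Schwarz inequality, $\int\zeta J^0(0,x)\,dx\le C\psi$. The terms containing $\nabla\zeta$ are supported in $S$ and contribute at most $C\psi$. Hence $\int\zeta J^0(t,x)\,dx\le C\psi$ for $0\le t\le1$. Adding a multiple of \eqref{ext}, we obtain
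\[
\int\zeta\,\big[te-x\cdot\pp+2(|x|-t)_+e\big]dx+\frac12\frac{d}{dt}\int\zeta w^2dx\le C\psi .
\]
The bracket is at least $\max(t,|x|)(e-v\cdot\pp)\ge0$. Indeed, there is equality for $|x|\le t$, and for $|x|>t$ one uses $|\pp|\le e$. Integrating in time and using \eqref{har}, we obtain \eqref{d1} and $\int\zeta w^2(t,x)\,dx\le C\psi$. Since $\kappa^2\le C\psi^{1/3}$, this also proves \eqref{d2}.
\end{proof}

We now cover $B_1$ by frames of smaller energy.

\begin{lemma}\label{sub}
There are absolute constants $c,s_0\in(0,\frac18)$ and $N_0\ge1$ with the following property. Let $0<s\le s_0$, and let $\phi$ be an $(H,\delta)$-wave with $\delta\le s^{20}$. Then there are a point $z_*\in B_1$, finitely many frames $\Phi_i(z)=z_i+\rho_i\Lambda_iz$, and numbers $\vartheta_i\in[s,1-c]$ such that:
\begin{itemize}
\item[(a)] the sets $\Phi_i(B_1)$ cover $B_1$, and $\Phi_i(B_{100})\subset B_2$;
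\item[(b)] $\phi_{\Phi_i}$ satisfies {\rm(iv)} with $\vartheta_iH$ in place of $H$;
\item[(c)] $\|\Lambda_i\|\le\vartheta_i^{-N_0}$ and $\Phi_i(B_1)\subset B(z_*,\vartheta_i^{-N_0}\rho_i)$;
\item[(d)] $\sum_{i:\,\vartheta_i>s}\vartheta_i^{N_0}\le\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a boosted frame.} Let $z_*\in B_1$, $R\le8$ and $0<\sigma\le\frac12$, and suppose that
\begin{equation}\label{sig}
\Psi(z_*,R)\le\sigma^8H,\qquad\sqrt\delta\le\sigma^8 .
\end{equation}
Take a point $z_1$ of the annulus $\mathcal A_R=\{z\in B_1:R/4\le|z-z_*|\le R/2\}$. Put $B'=B(z_1,\sigma^4R)$ and $v_1=v(z_1-z_*)$. Then $B'\subset B_2$. On $B'$ we have $R/8\le|z-z_*|\le R$ and $|v(z-z_*)-v_1|\le C\sigma^4$. So Lemma \ref{flux}(a) and \eqref{d1} give
\begin{equation}\label{null}
\int_{B'}e\,dz\le C\sigma^4RH,\qquad\int_{B'}(e-v_1\cdot\pp)\,dz\le C\sigma^8RH .
\end{equation}

Let
\[
\Pi(X,Y)=X\phi\,Y\phi-m(X,Y)\big(\tfrac12m^{\alpha\beta}\partial_\alpha\phi\,\partial_\beta\phi+\tfrac16\phi^6\big).
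\]
This form is nonnegative when $X$ and $Y$ are future causal for $m$. For $X_1=(1,v_1)$ we have $\Pi(\partial_t,X_1)=e-v_1\cdot\pp$. Since $2\partial_t-X_1$ is future causal, $\Pi(X_1,X_1)\le2\Pi(\partial_t,X_1)$. Hence the timelike vector $X=(1-\sigma^2)X_1+\sigma^2\partial_t$ satisfies
\[
\Pi(X,X)\le2(e-v_1\cdot\pp)+\sigma^4e .
\]
By \eqref{null}, $\int_{B'}\Pi(X,X)\,dz\le C\sigma^8RH$.

Let $\Lambda$ be the boost with $\Lambda\partial_t=\Gamma X$, $\Gamma>0$. Then $\Gamma\le1/\sigma$ and $\|\Lambda\|\le2/\sigma$. With $\rho=\sigma^5R/300$, the frame $\Phi^0(z)=z_1+\rho\Lambda z$ maps $B_{101}$ into $B'$. The energy density of $\phi_{\Phi^0}$ is $\rho^3\Gamma^2\,\Pi(X,X)\circ\Phi^0$. Its integral over $B_{101}$ is therefore at most
\[
\rho^{-1}\sigma^{-2}\cdot C\sigma^8RH\le C_1\sigma H ,
\]
with an absolute constant $C_1\ge1$. So there is $|\tau|\le\frac12$ such that, for $\Phi(z)=\Phi^0(z+(\tau,0))$, the function $\phi_\Phi$ satisfies (iv) with $C_1\sigma H$. We have
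\[
B(z_1,\rho\sigma/4)\subset\Phi(B_1)\subset\Phi(B_{100})\subset B'.
\]
Thus $\mathcal A_R$ is covered by the sets $\Phi(B_1)$ of at most $C\sigma^{-24}$ such frames.

\emph{Step 2: the center.} Fix $c<\frac18$ with $C_1(8c)^{1/8}\le\frac12$. Let $r_*$ be the largest $r\le1$ such that
\[
\int_{|y-x|\le r}e(t,y)\,dy\le(1-c)H\qquad\text{for all }(t,x)\in B_1 .
\]
By smoothness $r_*>0$. If $r_*<1$, equality holds at some point of $B_1$, which we call $z_*$. If $r_*=1$, put $z_*=0$.

Cover $B_1\cap B(z_*,r_*/c)$ using at most $Cc^{-4}$ frames $z\mapsto z_1+r_*z/100$, with $z_1$ in that set. Give each of them the weight $\vartheta=1-c$. They satisfy (b) by the definition of $r_*$.

\emph{Step 3: the annuli.} The rest of $B_1$ is empty if $r_*=1$. Otherwise it is covered by the annuli $\mathcal A_R$ with $R$ dyadic and $2r_*/c\le R\le8$. Write $z_*=(t_*,x_*)$. By Lemma \ref{flux}(a), the energy at time $t_*$ in $r_*\le|x-x_*|\le6R$ is at most $(c+C\delta)H$. If $s_0$ is small, it follows that
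\[
\Psi(z_*,R)\le\frac{r_*}RH+6(c+C\delta)H\le8cH .
\]
Define
\[
\sigma_R=\max\big\{(\Psi(z_*,R)/H)^{1/8},\ s/C_1\big\}.
\]
Then $s\le C_1\sigma_R\le\frac12$. Also \eqref{sig} holds with $\sigma=\sigma_R$, because $\sqrt\delta\le s^{10}\le(s/C_1)^8$ for small $s_0$. Cover $\mathcal A_R$ by the frames of Step 1, and give each the weight $\vartheta=C_1\sigma_R$.

Properties (a) and (b) are now clear. Property (c) holds for large $N_0$. Indeed, in Step 2 the set $\Phi(B_1)$ lies within $101\rho/c$ of $z_*$. In Step 3 it lies within $R=300\sigma_R^{-5}\rho$ of $z_*$, while $\|\Lambda\|\le2/\sigma_R$ and $\vartheta\le\frac12$.

Finally, if $C_1\sigma_R>s$ then $\sigma_R^8=\Psi(z_*,R)/H$. For $N_0\ge32$, the sum in (d) is therefore at most
\[
Cc^{-4}(1-c)^{N_0}+C\sum_{C_1\sigma_R>s}\sigma_R^{-24}(C_1\sigma_R)^{N_0}
\le Cc^{-4}(1-c)^{N_0}+CC_1^{32}\,2^{32-N_0}\sum_R\frac{\Psi(z_*,R)}H .
\]
By \eqref{sum}, this is at most $\frac12$ for a large absolute $N_0$.
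\end{proof}

\section{Non-concentration of the energy}

We first prove a local version of Lemma \ref{NC}. Call a disc $\{t\}\times\{|y-x|\le r\}$ \emph{heavy} if $(t,x)\in B_1$, $0<r\le1$ and $\int_{|y-x|\le r}\phi^2(t,y)\,dy\ge r^2/K$. By H\"older's inequality, a heavy disc satisfies
\begin{equation}\label{heavy}
\int_{|y-x|\le r}\phi^6(t,y)\,dy\ge\frac{1}{18K^3}.
\end{equation}

\begin{proposition}\label{loc}
There are absolute constants $K_0,N_2$ with the following property. Let $K\ge K_0$, and let $\phi$ be a $(K,K^{-N_2})$-wave. Let $r(t)$ be the least radius of a heavy disc at time $t$, or $\infty$ if there is none. Then $\int_{-1}^1dt/r(t)\le K^{N_2}$.
\end{proposition}

\begin{proof}
Put $s=K^{-5}$ and $L=s^{-2N_0}$.

\emph{Step 1: a tree of frames.} A node is a pair $(\Phi,\vartheta)$, and the root is $(\mathrm{id},1)$. Call a node \emph{active} if $\vartheta>s$. For each active node we apply Lemma \ref{sub} to $\phi_\Phi$, with $H=\vartheta K$, and take the pairs $(\Phi\circ\Phi_i,\vartheta\vartheta_i)$ as its children.

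By induction, every node has $\vartheta\ge s^2$, its Lorentz part has norm at most $\vartheta^{-N_0}\le L$, and $\Phi(B_{100})\subset B_{100}$. Apply \eqref{change} directly to $\phi$ and $\Phi$. It shows that $\phi_\Phi$ is a $(\vartheta K,CL^5s^{-2}K^{-N_2})$-wave. We choose $N_2$ so large that
\[
CL^5s^{-2}K^{-N_2}\le L^{-50}.
\]
Since $L^{-50}\le s^{20}$, the construction is legitimate. The tree is finite because $\vartheta_i\le1-c$.

By (d), the sum of $\vartheta^{N_0}$ over the active nodes of generation $k$ is at most $2^{-k}$. So there are at most $2s^{-N_0}\le L$ active nodes. For each of them, take the point $\Phi(z_*)$, where $z_*$ is the center given by Lemma \ref{sub}. These points form a set $\mathcal Z\subset B_2$ with $\#\mathcal Z\le L$.

\emph{Step 2: heavy discs lie near $\mathcal Z$.} We claim that every heavy disc, with center $z$ and radius $r$, satisfies
\begin{equation}\label{near}
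\operatorname{dist}(z,\mathcal Z)\le L^3r .
\end{equation}
Say that a node \emph{holds} the disc if $z\in\Phi(B_1)$ and the disc is contained in $\Phi(B_2)$. The root holds it.

Every node that holds the disc is active. To see this, let $\Lambda$ be its Lorentz part and $\Gamma=|\Lambda^0_0|\in[1,L]$. The preimage of the disc under $\Phi$ lies in a hyperplane of slope $(1-\Gamma^{-2})^{1/2}\le1-(2L^2)^{-1}$. Lemma \ref{flux}(b) therefore applies to $\phi_\Phi$. The spatial block of $\Lambda^{-1}$ has determinant $\pm\Gamma$, so the integral of $\phi_\Phi^6$ over the preimage, in the spatial variables, is $\Gamma$ times the integral in \eqref{heavy}. Thus $7\vartheta K\ge(18K^3)^{-1}$, and $\vartheta>s$ if $K>126$.

Choose a node $\Phi$ of maximal generation that holds the disc, and let $\rho$ be its dilation factor. By (a), it has a child $\Phi'=\Phi\circ\Phi_i$ with $z\in\Phi'(B_1)$. This child does not hold the disc. Since $\Phi'(B_2)\supset B(z,\rho\rho_i/L)$, we must have $r>\rho\rho_i/L$. On the other hand, (c) gives
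\[
|z-\Phi(z_*)|\le\rho L\cdot s^{-N_0}\rho_i\le L^2\rho\rho_i .
\]
This proves \eqref{near}.

\emph{Step 3: counting scales.} The times with $r(t)>L^{-3}$ contribute at most $2L^3$ to the integral. Suppose that $r=r(t)\le L^{-3}$, and choose a dyadic $R$ with $2L^3r\le R<4L^3r$. By \eqref{near}, a heavy disc of radius $r$ at time $t$ lies in $B(z_0,R)$ for some $z_0\in\mathcal Z$. Then \eqref{d2} gives
\[
\psi+\psi^{1/3}\ge(CKL^6)^{-1},\qquad\text{where }\psi=\Psi(z_0,R)+K^{1-N_2/2}.
\]
Since $L\ge K^{10}$ and $K^{1-N_2/2}\le L^{-21}$, this forces $\Psi(z_0,R)\ge L^{-21}$ when $K_0$ is large.

By \eqref{sum}, there are at most $CKL^{22}$ pairs $(z_0,R)$ with this property. The times assigned to one pair lie in an interval of length $2R$, and satisfy $1/r(t)\le4L^3/R$. Therefore
\[
\int_{-1}^1\frac{dt}{r(t)}\le2L^3+CKL^{25}\le L^{27}\le K^{N_2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{NC}]
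Put $N_1=2N_2+5$. The statement is scale invariant, so we may assume $|I|=c_0$, where $c_0=c_0(A)$ is small. The times with $r_K(t)\ge c_0$ contribute at most $1$.

Cover $\R^3$ by balls $|x-x_j|\le c_0$ with centers in a lattice. Choose cutoffs $\zeta_j\ge0$ with bounded overlap and gradients bounded by $C$, equal to $1$ on the doubled balls. By \eqref{hyp}, $-\Theta^0_0$ is comparable to $e$. So \eqref{div} and \eqref{small} give
\[
\sum_j\sup_{t\in I}\int\zeta_je\,dx\le C(E_I+\delta)\le K .
\]
At each time with $r_K(t)<c_0$, select a disc realizing $r_K(t)$. It satisfies \eqref{heavy}. Hence at most $CK^4$ of the balls contain the center of a selected disc. Fix one of them, fix $t_1\in I$, and put $g_0=g(t_1,x_j)$. It suffices to show that the corresponding times contribute at most $CK^{2N_2}$.

We first extend the solution beyond $I$. Let $\eta(t)$ be a smooth cutoff that equals $1$ on $I$, vanishes outside the $\tau$-neighborhood of $I$, and is monotone on each of the two transition layers. The coefficients $\tilde g=g_0+\eta(g-g_0)$ satisfy \eqref{hyp}. Continue $\phi|_I$ as a solution $\tilde\phi$ of
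\[
\partial_\alpha(\tilde g^{\alpha\beta}\partial_\beta\tilde\phi)=\tilde\phi^5+\eta F .
\]
The integral of $\|\partial\tilde g(t)\|_{C^3_x}$ over the layers is bounded independently of $\tau$. For small $\tau$, the $H^3\times H^2$ energy inequality therefore shows that $\tilde\phi$ crosses the layers smoothly, with bounds independent of $\tau$. Beyond the layers, the equation has constant coefficients and no source. There $\tilde\phi$ is global and smooth, by Grillakis' theorem \cite{Gr} that $-\phi_{tt}+\Delta\phi=\phi^5$ has a global smooth solution for all $C_0^\infty$ data.

On the layers $|\partial\tilde g|\le C|\eta'|+|\partial g|$, and $\int|\eta'|=2$. So for small $\tau$ the energy of $\tilde\phi$ is at most $CK$ at all times. In any ball of radius $C$ about $(t_1,x_j)$, \eqref{small} and continuity give $|\tilde g-g_0|\le C\delta$. In such a ball, the layers contribute at most $C\delta K+o(1)$ to the integral in (ii), as $\tau\to0$.

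Completing the square in the quadratic form $g_0$ gives an affine change of variables that sends $(t_1,x_j)$ to the origin, preserves time slices and turns $g_0$ into $m$. Its linear part and the inverse of that part are bounded in terms of $A$. In the new variables, $\tilde\phi$ is a $(K^2,C\delta K)$-wave. If $C_0$ is large, it is therefore a $(K^2,K^{-2N_2})$-wave. If $c_0$ is small, each selected disc of radius $r$ under consideration is mapped into a disc of radius $Cr\le1$ centered in $B_1$, and this disc is heavy for the parameter $K^2$. Proposition \ref{loc} gives the required bound $CK^{2N_2}$.
\end{proof}

\section{Global existence and scattering}

The following lemma converts non-concentration into a spacetime bound.

\begin{lemma}\label{conv}
Let $\phi$ be a smooth solution of $P\phi=\phi^5$ on a compact interval $I$, with compact spatial support, and let $E\ge1+E_I$. Suppose that \eqref{str} holds for $(p,q)=(4,12)$ on all subintervals of $I$, with a uniform constant. If $K=C_2E^7$ and $C_2$ is large in terms of that constant, then
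\[
\|\phi\|_{L^5(I;L^{10})}^5\le1+CE\int_I\frac{dt}{r_K(t)} .
\]
\end{lemma}

\begin{proof}
At time $t$, write $\phi=\phi_{lo}+\phi_{hi}$ with $\phi_{hi}=\sum_{\lambda>1/r_K(t)}\Delta_\lambda\phi$. Bernstein's inequality gives $\|\phi_{lo}\|_{L^{10}}^5\le C\|\phi\|_{L^6}^5/r_K\le CE/r_K$.

For $\lambda>1/r_K$, the definition of $r_K$ and the rapid decay of the kernel of $\Delta_\lambda$ give $\|\Delta_\lambda\phi\|_{L^\infty}\le C\lambda^{1/2}K^{-1/2}$. The refined Sobolev inequality of G\'erard, Meyer and Oru \cite{GMO} states that
\[
\|f\|_{L^6}^6\le C\|\nabla f\|_{L^2}^2\Big(\sup_\lambda\lambda^{-1/2}\|\Delta_\lambda f\|_{L^\infty}\Big)^4 .
\]
Thus $\|\phi_{hi}\|_{L^6}^6\le CEK^{-2}$. Since $\|f\|_{L^{10}}^5\le\|f\|_{L^6}\|f\|_{L^{12}}^4$, we obtain
\begin{equation}\label{pt}
\|\phi(t)\|_{L^{10}}^5\le\frac{CE}{r_K(t)}+CE^{1/6}K^{-1/3}\|\phi(t)\|_{L^{12}}^4 .
\end{equation}

Let $J\subset I$ be an interval with $\|\phi\|_{L^5(J;L^{10})}=1$. By \eqref{str}, $\|\phi\|_{L^4(J;L^{12})}^4\le CE^2$. The last term of \eqref{pt} then has integral at most $CE^{13/6}K^{-1/3}\le\frac12$ over $J$. Hence $CE\int_Jdt/r_K\ge\frac12$. To conclude, divide $I$ into such intervals and one remainder on which the norm is at most $1$.
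\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Regular coefficients.} Let $g$ be regular and $f_1,f_2\in C_0^\infty$. There is a maximal smooth solution, with compact spatial support. It can be continued as long as it stays bounded. The bound $E_I\le Ce^{CM(I)}E(t_1)$ follows from \eqref{div} and Gronwall's inequality.

Let $I$ be a compact subinterval of the interior of the lifespan with $M(I)\le1$. Put $E=1+E_I$, $K=C_2E^7$ and $\delta=K^{-N_1}$, with $C_2\ge C_0$. Divide $I$ into at most $CE/\delta$ intervals $J$ with $M(J)\le\delta/(CE)$. As in \eqref{osc},
\[
|g(t,x)-g(s,y)|\le CM(J)\big(1+|x-y|/|J|\big)\qquad(t,s\in J).
\]
So \eqref{small} holds on each $J$, with $F=0$. Lemmas \ref{NC}, \ref{STR} and \ref{conv} give
\begin{equation}\label{apr}
\|\phi\|_{L^5(I;L^{10})}^5\le1+CE^2K^{2N_1}\le C(1+E_I)^N,\qquad N=14N_1+2 .
\end{equation}

Suppose that the lifespan ends at a finite time $T^*$. By \eqref{apr}, $\phi\in L^5L^{10}$ up to $T^*$. Differentiate the equation:
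\[
P\partial_k\phi=5\phi^4\partial_k\phi-\partial_\alpha\big((\partial_kg^{\alpha\beta})\partial_\beta\phi\big).
\]
Eliminate $\phi_{tt}$ from the last term by using the equation. For intervals $J$ in a fixed neighborhood of $T^*$, the right side has $L^1(J;L^2)$ norm at most
\[
5\|\phi\|_{L^5(J;L^{10})}^4\|\nabla\phi\|_{L^5(J;L^{10})}+C_g|J|\,\|\partial\nabla\phi\|_{L^\infty(J;L^2)}+C_{g,\phi}.
\]
Take $J=[T_1,T_2]$, with $T_1$ close to $T^*$ and any $T_2<T^*$. In \eqref{str} for $\nabla\phi$, the first two terms can then be absorbed. Thus $\phi$ stays bounded in $\dot H^1\cap\dot H^2\subset L^\infty$, a contradiction. The same argument applies backward in time, so $\phi$ is global and smooth.

If $g$ is merely smooth and satisfies \eqref{hyp}, replace it by $m$ outside a large compact set, using a convex combination. Finite speed of propagation then gives a global smooth solution for $C_0^\infty$ data.

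\emph{General coefficients.} Let $I\ni t_0$ be compact with $M(I)\le1$. Approximate $g$ by regular coefficients as in Section 2, and approximate the data in $\HH$ by $C_0^\infty$ data. By \eqref{apr}, the resulting solutions are bounded in the energy space and in $L^5(I;L^{10})$. A subsequence converges weakly, and strongly in $L^r_{loc}$ for $r<6$. Its limit $\phi$ solves \eqref{eq} on $I$ and satisfies
\[
E_I\le CE(t_0),\qquad\|\phi\|_{L^5(I;L^{10})}^5\le C(1+E(t_0))^N .
\]
Since $\phi^5\in L^1(I;L^2)$, the linear theory gives $(\phi,\phi_t)\in C(I;\HH)$.

For two solutions we have
\[
\|\phi^5-\tilde\phi^5\|_{L^1L^2}\le C\big(\|\phi\|_{L^5L^{10}}^4+\|\tilde\phi\|_{L^5L^{10}}^4\big)\|\phi-\tilde\phi\|_{L^5L^{10}} .
\]
Using \eqref{str} on subintervals where the two norms in parentheses are small, we obtain uniqueness and Lipschitz dependence.

A compact interval $I$ can be divided into at most $1+M(I)$ intervals with $M\le1$. Iterating over them gives the global solution, the energy bound and \eqref{poly}. Other intervals follow by exhaustion. Finally, if $M(\R)<\infty$, then the linear propagator is uniformly bounded on $\HH$ and $\phi^5\in L^1(\R;L^2)$. The Duhamel integral converges at $\pm\infty$, so $\phi$ scatters.
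\end{proof}

\begin{proof}[Proof of Theorem \ref{AF}]
We use two known consequences of \eqref{af} for small $\varepsilon$. The first is the global Strichartz inequality of Metcalfe and Tataru \cite{MT}, in the form used in \cite{LT}: estimate \eqref{str} holds for $(p,q)=(4,12)$ and $(5,10)$ on all intervals, with a uniform constant. The second is the nonlinear local energy estimate of Looi and Tohaneanu \cite[Theorem 4.1]{LT}:
\begin{equation}\label{led}
E_\R+\ell(\R)\le CE(t_0),\qquad\ell(I):=\int_I\int\jb x^{-1-\gamma}\big(e+\jb x^{-2}\phi^2\big)\,dx\,dt .
\end{equation}
Mollification preserves \eqref{af} up to a constant factor. By the limiting argument above, we may assume that $g$ is regular and that the data are in $C_0^\infty$.

Put $E=1+E_\R$, $K=C_2E^7$ and $\delta=(4K)^{-N_1}$, with $C_2$ large. Let $R$ and $1/\beta$ be large powers of $K$, chosen in this order so that $R^{-\gamma}+(R^\gamma\beta)^{1/2}$ is much smaller than $\delta$. Put $I_k=[kR,(k+1)R]$. By \eqref{led}, any finite run of consecutive $I_k$ can be divided into at most $CE/\beta$ blocks $I$, each of which is a single $I_k$ or satisfies $\ell(I)\le\beta$. On a single $I_k$ we have $M(I_k)\le CR$, and \eqref{poly} gives a polynomial bound. It remains to treat a block with $\ell(I)\le\beta$.

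Let $\zeta$ be a smooth cutoff, equal to $0$ for $|x|\le1$ and to $1$ for $|x|\ge2$, and put $\zeta_R=\zeta(\cdot/R)$. For $I_k\subset I$ put $\epsilon_k=R^\gamma\ell(I_k)$. There is $t_k\in I_k$ with
\[
\int_{|x|\le8R}(e+R^{-2}\phi^2)(t_k,x)\,dx\le C\epsilon_k .
\]
The solution with data $(1-\zeta_{4R})(\phi,\phi_t)(t_k)$ at time $t_k$ has energy at most $C\epsilon_k$, which is small. By the global Strichartz inequality and a continuity argument, its $L^5L^{10}$ norm is at most $C\epsilon_k^{1/2}$. It agrees with $\phi$ on $I_k\times\{|x|\le2R\}$, since the speed of propagation is at most $2$. So, in that region,
\begin{equation}\label{tube}
\|\partial\phi\|_{L^\infty L^2}+R^{-1}\|\phi\|_{L^\infty L^2}+\|\phi\|_{L^\infty L^6}+\|\phi\|_{L^5L^{10}}\le C\epsilon_k^{1/2}.
\end{equation}

Now put $\tilde\phi=\zeta_R\phi$ and $\tilde g=m+\zeta_{R/2}(g-m)$. Then $\tilde g=g$ on the support of $\tilde\phi$, and
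\[
\partial_\alpha(\tilde g^{\alpha\beta}\partial_\beta\tilde\phi)=\tilde\phi^5+F,\qquad F=[P,\zeta_R]\phi+(\zeta_R-\zeta_R^5)\phi^5 .
\]
The source is supported in $R\le|x|\le2R$, and $|F|\le C(R^{-1}|\partial\phi|+R^{-2}|\phi|+|\phi|^5)$. By \eqref{tube} and H\"older's inequality,
\[
\int_I\int|F||\partial\tilde\phi|\le C\sum_{I_k\subset I}\epsilon_k\le CR^\gamma\beta,\qquad\sup_{t\in I}\|F(t)\|_{L^{6/5}}\le C(R^\gamma\beta)^{1/2}.
\]
Also $|\tilde g-m|\le CR^{-\gamma}$ and $\int_I\int|\partial\tilde g||\partial\tilde\phi|^2\le C\ell(I)\le C\beta$. By Hardy's inequality, $\tilde\phi$ has energy at most $CE$. Hence Lemma \ref{NC} applies to $\tilde\phi$ with parameter $4K$.

By \eqref{tube}, on any spatial ball of radius $r$ we have
\[
r^{-1}\|\phi-\tilde\phi\|_{L^2}\le C\|\phi-\tilde\phi\|_{L^6}\le\tfrac12K^{-1/2}.
\]
So the radius $r_K$ of $\phi$ is at least the radius $r_{4K}$ of $\tilde\phi$, and $\int_Idt/r_K\le(4K)^{N_1}$. Lemma \ref{conv} gives a polynomial bound on $I$. Summing over the blocks bounds $\|\phi\|_{L^5(\R;L^{10})}$ by a polynomial in $E$. Scattering follows as before, since the linear propagator is uniformly bounded on $\HH$.
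\end{proof}

\section{Nonexistence below Lipschitz regularity}

\begin{proof}[Proof of Theorem \ref{sharp}]
We adapt the linear construction of Colombini, De Giorgi and Spagnolo \cite{CDS}. The functions
\[
\alpha_\epsilon(s)=1+2\epsilon\sin2s-\epsilon^2\sin^4s,\qquad w_\epsilon(s)=\sin s\,\exp\Big(-\epsilon\int_0^s\sin^2s'\,ds'\Big)
\]
satisfy $w_\epsilon''+\alpha_\epsilon w_\epsilon=0$. For $n\in\mathbb N\cup\{0\}$ we have $\alpha_\epsilon(2\pi n)=1$, $w_\epsilon(2\pi n)=0$ and $w_\epsilon'(2\pi n)=e^{-\pi\epsilon n}$.

Fix a small $c>0$. For a sequence $\lambda_k\to\infty$, put
\[
\epsilon_k=c\,\omega(1/\lambda_k),\qquad n_k=\lceil k/\epsilon_k\rceil,\qquad t_k=2\pi n_k/\lambda_k .
\]
Since $\omega(h)/h\to\infty$, we can choose the $\lambda_k$ inductively so that
\[
\lambda_1\ge3,\qquad\lambda_{k+1}\ge2\lambda_k,\qquad t_k\le e^{-k},\qquad2t_{k+1}<\min(t_k,1/\lambda_k).
\]
Let $a(t)=\alpha_{\epsilon_k}(\lambda_kt)$ on $[t_k,2t_k]$, and $a=1$ elsewhere. Then $a-1$ is a sum of disjointly supported functions $a_k$. By concavity of $\omega$,
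\[
|a_k(t)-a_k(s)|\le C\epsilon_k\min(1,\lambda_k|t-s|)\le Cc\,\omega(|t-s|).
\]
So $a$ has the required properties if $c$ is small.

Let $y_k$ be the solution of $y_k''+\lambda_k^2ay_k=0$ that equals $w_{\epsilon_k}(\lambda_k(t-t_k))$ on $[t_k,2t_k]$. Put $Y_k=(y_k^2+\lambda_k^{-2}y_k'^2)^{1/2}$. Then $Y_k=1$ on $[2t_{k+1},t_k]$, and $Y_k$ changes by a bounded factor on $[0,2t_{k+1}]$. Thus
\[
Y_k(0)\ge1/C,\qquad Y_k\le C\ \text{ on }[0,2t_k],\qquad Y_k(2t_k)\le e^{-\pi k}.
\]

Fix a real Schwartz function $\varphi\ne0$ with Fourier support in the unit ball. Let $\varphi_k$ be $\varphi(x)\cos(\lambda_kx_1)$, normalized in $L^2$. These functions are orthonormal, and
\[
\|\varphi_k\|_{L^6}+\lambda_k\|\varphi_k\|_{\dot H^{-1}}+\|(\Delta+\lambda_k^2)\varphi_k\|_{\dot H^{-1}}\le C .
\]
For $\eta>0$ take the data
\[
f_1=-\eta\sum_kk^{-1}\lambda_k^{-2}y_k'(0)\varphi_k,\qquad f_2=\eta\sum_kk^{-1}y_k(0)\varphi_k .
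\]
Their norm in $\HH$ is at most $C\eta$.

Suppose that there is a solution with $(\phi,\phi_t)\in L^\infty([0,T];\HH)$, and let constants now depend on it. The functions $u_k(t)=\int\phi\,\varphi_k\,dx$ satisfy $|u_k'|+\lambda_k|u_k|\le C$ and
\[
|u_k''+\lambda_k^2au_k|=\Big|a\int\phi\,(\Delta+\lambda_k^2)\varphi_k\,dx-\int\phi^5\varphi_k\,dx\Big|\le C .
\]
For large $k$, the Wronskian $W_k=u_k'y_k-u_ky_k'$ therefore satisfies $|W_k'|\le C$ on $[0,2t_k]$ and $|W_k(2t_k)|\le Ce^{-\pi k}$. Hence $|W_k(0)|\le Ce^{-k}$. But $W_k(0)=\eta k^{-1}Y_k(0)^2\ge\eta/(Ck)$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BG} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999), 131--175.
\bibitem{BS} H. Bahouri and J. Shatah, Decay estimates for the critical semilinear wave equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998), 783--789.
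\bibitem{BSS} M. Blair, H. Smith and C. Sogge, Strichartz estimates for the wave equation on manifolds with boundary, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1817--1829.
\bibitem{Bo} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, J. Amer. Math. Soc. 12 (1999), 145--171.
\bibitem{BLP} N. Burq, G. Lebeau and F. Planchon, Global existence for energy critical waves in 3-D domains, J. Amer. Math. Soc. 21 (2008), 831--845.
\bibitem{CM} R. Coifman and Y. Meyer, Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires, Ann. Inst. Fourier 28 (1978), 177--202.
\bibitem{CDS} F. Colombini, E. De Giorgi and S. Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, Ann. Scuola Norm. Sup. Pisa 6 (1979), 511--559.
\bibitem{DL} B. Dodson and S. Looi, Quantitative scattering for the energy-critical wave equation on asymptotically flat spacetimes, arXiv:2509.12424.
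\bibitem{FM} D. Frey and Y. Mesfun, Global Strichartz estimates for wave equations with time-dependent structured Lipschitz coefficients, arXiv:2606.25805.
\bibitem{GMO} P. G\'erard, Y. Meyer and F. Oru, In\'egalit\'es de Sobolev pr\'ecis\'ees, S\'eminaire \'Equations aux D\'eriv\'ees Partielles 1996--1997, \'Ecole Polytechnique, Exp. IV.
\bibitem{Gr} M. Grillakis, Regularity and asymptotic behavior of the wave equation with a critical nonlinearity, Ann. of Math. 132 (1990), 485--509.
\bibitem{IM} S. Ibrahim and M. Majdoub, Solutions globales de l'\'equation des ondes semi-lin\'eaire critique \`a coefficients variables, Bull. Soc. Math. France 131 (2003), 1--22.
\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, Acta Math. 201 (2008), 147--212.
\bibitem{KST1} H. Koch, H. Smith and D. Tataru, Subcritical $L^p$ bounds on spectral clusters for Lipschitz metrics, Math. Res. Lett. 15 (2008); arXiv:0709.2764.
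\bibitem{KST2} H. Koch, H. Smith and D. Tataru, Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics, Amer. J. Math. 136 (2014); arXiv:1207.2417.
\bibitem{LT} S.-Z. Looi and M. Tohaneanu, Scattering for critical wave equations with variable coefficients, Proc. Edinb. Math. Soc. 64 (2021); arXiv:1912.06795.
\bibitem{MT} J. Metcalfe and D. Tataru, Global parametrices and dispersive estimates for variable coefficient wave equations, Math. Ann. 353 (2012), 1183--1237.
\bibitem{Na} K. Nakanishi, Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power, Internat. Math. Res. Notices (1999), 31--60.
\bibitem{Ra} J. Rauch, The $u^5$ Klein--Gordon equation, in Nonlinear Partial Differential Equations and their Applications, Pitman Res. Notes Math. 53 (1981), 335--364.
\bibitem{SS} J. Shatah and M. Struwe, Well-posedness in the energy space for semilinear wave equations with critical growth, Internat. Math. Res. Notices (1994), 303--309.
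\bibitem{Sm} H. Smith, A parametrix construction for wave equations with $C^{1,1}$ coefficients, Ann. Inst. Fourier 48 (1998), 797--835.
\bibitem{SSo} H. Smith and C. Sogge, On Strichartz and eigenfunction estimates for low regularity metrics, Math. Res. Lett. 1 (1994), 729--737.
\bibitem{STa} H. Smith and D. Tataru, Sharp counterexamples for Strichartz estimates for low regularity metrics, Math. Res. Lett. 9 (2002), 199--204.
\bibitem{St} M. Struwe, Globally regular solutions to the $u^5$ Klein--Gordon equation, Ann. Scuola Norm. Sup. Pisa 15 (1988), 495--513.
\bibitem{Tao} T. Tao, Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions, Dyn. Partial Differ. Equ. 3 (2006), 93--110.
\bibitem{Ta} D. Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, J. Amer. Math. Soc. 15 (2002), 419--442.
\bibitem{ZL} Y. Zhou and N.-A. Lai, Global existence of critical nonlinear wave equation with time dependent variable coefficients, arXiv:1003.1818.
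\end{thebibliography}

\end{document}
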